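\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fb}{\mathfrak b}\newcommand{\fl}{\mathfrak l}
\newcommand{\cB}{\mathcal B}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\pD}{{}^p\!D}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\MS}{SS}

\title{A Lefschetz theorem for subgroups of semiabelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
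\begin{abstract}
Let $G$ be a complex semiabelian variety with Lie algebra $\fg$, let $Y$ be a smooth variety of dimension $n$, finite over $G$, and let $\wt Y\to\fg$ be its pullback along the exponential map. We prove that there are finitely many algebraic subgroups of $G$ such that, for every affine subspace $L\subset\fg$ of codimension $k$ transverse to them, $\wt Y$ is $(n-k)$-connected relative to the preimage of $L$. We also treat perverse sheaves and non-transverse subspaces. This extends Simpson's Lefschetz theorem from one holomorphic one-form to several. We deduce Bertini theorems valid on every coset of a subgroup, among them the analogue for abelian varieties of the toric Bertini theorem of Fuchs, Mantova and Zannier.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent Let $G$ be a semiabelian variety over $\C$ and let $f:Y\to G$ be a morphism of varieties. For a variety mapping to projective space, the theorems of Bertini and Lefschetz describe the preimages of linear subspaces. It is natural to ask for their analogues on $G$, with cosets of connected complex Lie subgroups in place of linear subspaces. The classical proofs break down here. Algebraic subgroups have trivial normal bundle and form a discrete family, in general of unbounded degree. The other subgroups cut out on $Y$ the leaves of a foliation, which are often dense.

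\medskip
\noindent To formulate the question, let $\exp:\fg\to G$ be the exponential map and let $\wt f:\wt Y:=Y\times_G\fg\to\fg$ be the pullback of $f$. For a complex subspace $\fh\subsetneq\fg$ of codimension $k$ and a translate $L$ of $\fh$, set
$$Y_L:=\wt f^{-1}(L).$$
The $Y_L$ are the fibers of the map $\wt Y\to\C^k$ obtained by integrating $k$ invariant one-forms. If $\fh$ is the Lie algebra of an algebraic subgroup $H$, they are covering spaces of the varieties $f^{-1}(a+H)$. The problem is to compare $Y_L$ with $\wt Y$. It has been solved in two extreme cases: for $k=1$, and for covers of a torus.

\begin{fact}[Simpson \cite{Si}]\label{F:Simpson}
Assume $Y$ is smooth, connected and projective, $f$ is the Albanese map, and $\fh$ is the kernel of a one-form $\alpha$. Unless $\alpha$ is pulled back from a curve, every pair $(\wt Y,Y_L)$ is $1$-connected. If $\alpha$ has isolated zeros, it is $(\dim Y-1)$-connected.
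\end{fact}

\noindent Following Zannier, say that $f$ satisfies (PB) if the pullback of $Y$ along $[m]:G\to G$ is irreducible for every $m\ge1$. Equivalently, $\wt Y$ is irreducible.

\begin{fact}[Zannier \cite{Za}, Fuchs--Mantova--Zannier \cite{FMZ}]\label{F:FMZ}
Assume $G$ is a torus and $f$ is finite, surjective and satisfies \textup{(PB)}. There are finitely many proper algebraic subgroups such that, if a subtorus $H$ lies in none of them, the preimage of every coset of $H$ is irreducible.
\end{fact}

\noindent Fact \ref{F:Simpson} has quasi-projective versions for one form \cite{CS,RG,Ro,Li}. For several forms on a projective variety, connectedness statements were given by Katzarkov \cite[\S2]{Ka}; see also \cite{Ey}. Higher connectivity was obtained by Llosa Isenrich \cite{Ll}, building on \cite{DPS}, for generic fibers of certain maps onto compact tori that carry a full flag of subtori. The Lefschetz theorems of \cite{De} rest on non-degeneracy or positivity hypotheses. Non-emptiness of $Y_L$ is studied in \cite{Ga1,Ga2}. As for Fact \ref{F:FMZ}, a weaker form for powers of an elliptic curve is in \cite[\S5]{Za}, and the authors of \cite[\S1.1]{FMZ} point out that none of their results was known for powers of abelian varieties.

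\medskip
\noindent We treat every $G$, every $k$ and every $L$. Let $X\subset G$ be a non-empty closed subvariety. Fix an equivariant projective compactification $\overline G$ of $G$. A \emph{limit} of $X$ is the intersection with $G$ of a flat limit of translates of $\overline X$. For a connected algebraic subgroup $B$, with Lie algebra $\fb$, set
$$d_X(B):=\max\{\dim(X'\cap B)\mid X'\text{ a limit of }X\}\le\dim B.$$
If $G$ is an abelian variety, this is the largest dimension of a fiber of $X\to G/B$. Given a finite set $\cB\ni0$ of connected algebraic subgroups, set
$$\kappa(\fh):=\max\{d_X(B)+\codim(\fh+\fb)\mid B\in\cB,\ \fh+\fb\ne\fg\}.$$
One has $k\le\kappa(\fh)\le\dim G$. Call $\fh$ \emph{transverse to $\cB$} if $\fh\cap\fb=0$ or $\fh+\fb=\fg$ for each $B\in\cB$. This is a dense Zariski-open condition on $\fh$, and it implies $\kappa(\fh)=k$. If $G$ is a simple abelian variety, it always holds.

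Given a stratification $\cS$ of $X$, let $\pD^{\ge0}_\cS(\fg)$ consist of the complexes on $\fg$ that are supported on $\exp^{-1}X$, locally constant along the lifted strata, and in perverse degrees $\ge0$. Our main result is the following.

\begin{theorem}\label{T:sheaf}
There is a finite set $\cB$, depending only on $(X,\cS)$, such that for every $\fh\subsetneq\fg$, every translate $L$ of $\fh$ and every $K\in\pD^{\ge0}_\cS(\fg)$,
$$H^i(\fg,L;K)=0\qquad\text{for } i\le-\kappa(\fh).$$
\end{theorem}

\noindent When $f$ is quasi-finite, we take $X=\overline{f(Y)}$ with a stratification adapted to $f$ (\S\ref{S:adapted}). The set $\cB$ constructed in \S\ref{S:finite} then depends only on $f$.

\begin{theorem}\label{T:homotopy}
Assume $Y$ is smooth of pure dimension $n$ and $f$ is finite. For every $\fh\subsetneq\fg$ and every translate $L$ of $\fh$, the pair $(\wt Y,Y_L)$ is $(n-\kappa(\fh))$-connected. In particular, it is $(n-k)$-connected if $\fh$ is transverse to $\cB$.
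\end{theorem}

\noindent Theorem \ref{T:sheaf} gives a Bertini theorem in which $f(Y)$ may have any codimension.

\begin{corollary}\label{C:Bertini}
Assume $Y$ is irreducible of dimension $n$ and $f$ is quasi-finite.
\begin{enumerate}
\item If $\kappa(\fh)\le n-2$ then, for every translate $L$ of $\fh$, each irreducible component of $\wt Y$ meets $Y_L$ in a non-empty irreducible analytic set. If $Y$ is smooth, $(\wt Y,Y_L)$ is moreover $1$-connected.
\item If $\fh$ is transverse to $\cB$ and $k=n-1$, the same holds for almost every translate $L$.
\end{enumerate}
\end{corollary}

\noindent For covers of abelian varieties we can also handle every coset in relative dimension one. This is the abelian analogue of Fact \ref{F:FMZ}.

\begin{corollary}\label{C:covers}
Assume $G$ is an abelian variety and $f$ is quasi-finite, dominant and satisfies \textup{(PB)}. There are finitely many proper abelian subvarieties such that, if an abelian subvariety $H$ lies in none of them, $f^{-1}(a+H)$ is irreducible for every $a\in G$.
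\end{corollary}

\noindent The proof applies Corollary \ref{C:Bertini} to a line which is in general irrational. Corollary \ref{C:covers} is also closely related to Yamanoi's results on varieties of maximal Albanese dimension \cite{Ya}, which we do not use. We do not prove irreducibility on every coset in relative dimension one beyond this case; in particular we do not recover all of Fact \ref{F:FMZ}.

In the language of one-forms, a special case of our results reads as follows (see Corollary \ref{C:forms}).

\begin{corollary}\label{C:simple}
Let $Y$ be a smooth connected projective variety of dimension $n$ with simple Albanese variety, and let $f$ be its Albanese map. Let $F:\wt Y\to\C^k$ integrate $k$ linearly independent holomorphic one-forms. If $k<\dim f(Y)$, every pair $(\wt Y,F^{-1}(c))$ is $1$-connected. If $f$ is finite, every such pair is $(n-k)$-connected.
\end{corollary}

\noindent The difficulty is that $\wt Y\to\C^k$ is not proper and its critical values may be dense. As in \cite{Si}, we work in tubes of uniform width around a leaf and treat the critical points separately. Here Ax's theorem shows that, for suitable $\fh$, the critical points are isolated in every leaf of every limit of $X$. This allows us to build a slowly varying exhaustion function which is constant near all points that are close to being critical. Morse theory for this function has no contribution from infinity.

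\medskip
\noindent\textbf{Organization of the paper.} Section \ref{S:review} collects the results we quote. In Section \ref{S:tame} we construct the set $\cB$ and the exhaustion function. Section \ref{S:proofs} contains the proofs of the two theorems and of Corollaries \ref{C:Bertini} and \ref{C:covers}. Section \ref{S:app} gives applications and examples.

\begin{center}\textbf{Notation and conventions}\end{center}

\noindent Varieties are reduced, separated and of finite type over $\C$, and carry the classical topology. The law of $G$ is written additively. A pair $(Y,Z)$ is \emph{$m$-connected} if every map $(D^i,S^{i-1})\to(Y,Z)$ with $0\le i\le m$ deforms into $Z$ relative to $S^{i-1}$. Sheaves are sheaves of abelian groups, with no finiteness condition on stalks, and complexes are bounded.

A \emph{stratification} is a finite partition into smooth irreducible locally closed subvarieties satisfying Verdier's condition (w), that is, the $\mu$-condition of \cite{KS}. We identify a complex covector with its real part and write $T^*G=G\times\fg^*$. A conic subanalytic subset of a cotangent bundle is \emph{isotropic} if the Liouville form vanishes on its smooth locus. Its conic subanalytic subsets are then isotropic too.

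\section{Microsupport and functional transcendence}\label{S:review}

\subsection{Microsupport} Fix $(X,\cS)$. Let $\Lambda:=\bigcup_{S\in\cS}T_S^*G$, a closed conic Lagrangian subvariety of $T^*G$, and let $\wt\Lambda\subset T^*\fg$ be its pullback. For $V\subset\fg$ open, $\pD^{\ge0}_\cS(V)$ consists of the complexes $K$ supported on $V\cap\exp^{-1}X$ whose cohomology sheaves are locally constant on each $\wt S:=V\cap\exp^{-1}S$, and such that $i_{\wt S}^!K\in D^{\ge-\dim S}$. Their microsupport satisfies $\MS(K)\subset\wt\Lambda$ \cite[Prop.~8.4.1]{KS}.

\begin{fact}[{\cite[\S\S5.1, 5.4, 8.5, 10.3]{KS}}]\label{F:KS}
Let $K$ be a complex on a manifold $M$ and let $\psi:M\to\R$ be smooth.
\begin{enumerate}
\item If $d\psi(x)\notin\MS(K)$ then $(R\Gamma_{\{\psi\ge\psi(x)\}}K)_x=0$.
\item If $\psi(x)=0$, $d\psi(x)\neq0$ and $\pm d\psi(x)\notin\MS(K)$ then, at $x$,
$$\MS(R\Gamma_{\{\psi\ge0\}}K)\subset\MS(K)-\R_{\ge0}d\psi,\qquad\MS(K_{\{\psi<0\}})\subset\MS(K)+\R\,d\psi.$$
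\item Let $i$ be the inclusion of a closed submanifold whose conormal bundle meets $\MS(K)$ only in the zero section. Then $\MS(i^*K)$ consists of restrictions of covectors of $\MS(K)$, and $i^*K\otimes i^!\Z\simeq i^!K$.
\item If $q:M\to M'$ is proper on the support of $K$, every $\zeta\in\MS(Rq_*K)$ pulls back to a covector of $\MS(K)$ at some point of the fiber.
\end{enumerate}
Assume now that $M$ is a complex manifold.
\begin{enumerate}\setcounter{enumi}{4}
\item $K$ is weakly $\C$-constructible if $\MS(K)$ lies in a closed $\C^\times$-conic isotropic analytic subset.
\item Let $K$ be weakly $\C$-constructible and in $\pD^{\ge0}$. Its restriction to a closed complex submanifold of codimension $k$ is in $\pD^{\ge-k}$. If $M$ is Stein, $q:M\to M'$ is holomorphic and $Rq_!K$ is weakly $\C$-constructible, then $Rq_!K\in\pD^{\ge0}$.
\end{enumerate}
\end{fact}

\subsection{Ax's theorem}

\begin{fact}[\cite{Ax}; see also \cite{Ki}]\label{F:Ax}
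Let $B$ be a semiabelian variety and $V\subset\fb\times B$ an irreducible subvariety. Let $W$ be an irreducible component of the intersection of $V$ with the graph of $\exp$. If the image of $W$ in $B$ lies in no coset of a proper algebraic subgroup, then $\dim W\le\dim V-\dim B$.
\end{fact}

\subsection{Adapted stratifications}\label{S:adapted} Let $f:Y\to G$ be quasi-finite, with $Y$ of pure dimension $n$ and smooth locus $Y^{\rm sm}$. Factor $f$ as an open immersion $Y\subset\overline Y$ followed by a finite map $\overline Y\to X=\overline{f(Y)}$. Stratify this finite map so that $Y$ and $Y^{\rm sm}$ are unions of strata \cite{Ve}. We call the resulting stratification $\cS$ of $X$ \emph{adapted} to $f$. It has two properties.
\begin{itemize}
\item[(A1)] Each stratum of $Y$ is \'etale over a stratum of $X$. Hence, if $f^*\xi$ vanishes at $p\in Y^{\rm sm}$, then $(f(p),\xi)\in\Lambda$.
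\item[(A2)] If $V\subset\fg$ is open and $\cL$ is a local system on the preimage of $V$ in $\wt Y^{\rm sm}$, the derived direct image of $\cL[n]$ lies in $\pD^{\ge0}_\cS(V)$.
\end{itemize}
Property (A2) follows from Thom's isotopy lemma and the left $t$-exactness of direct images under open immersions and finite maps.

\begin{lemma}\label{L:H0}
Let $(Y,Z)$ be a pair of complex analytic spaces. If $H^0(Y,\cL)\to H^0(Z,\cL)$ is bijective for every local system $\cL$ on $Y$, then $(Y,Z)$ is $1$-connected.
\end{lemma}
\begin{proof} The constant sheaf shows that $\pi_0(Z)\to\pi_0(Y)$ is bijective, so we may assume both spaces are connected. Let $\pi'$ be the image of $\pi_1(Z)$ in $\pi=\pi_1(Y)$. In the module of functions $\pi/\pi'\to\Z$, the indicator of the trivial coset is $\pi'$-invariant, hence $\pi$-invariant. Thus $\pi'=\pi$.
\end{proof}

\section{Tame subspaces}\label{S:tame}

\subsection{Limits of translates} Let $\mathbb P$ be the space of lines in $\fg^*$ and $\mathbb P\Lambda\subset G\times\mathbb P$ the projectivization of $\Lambda$. Let
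$$T\subset{\rm Hilb}(\overline G)\times{\rm Hilb}(\overline G\times\mathbb P)$$
be the closure of the $G$-orbit of $(\overline X,\overline{\mathbb P\Lambda})$. It is a projective variety. Restricting the universal families to $G$, one gets for each $t\in T$ a limit $X_t$ of $X$ and a cone $\Lambda_t\subset G\times(\fg^*\smallsetminus0)$. These form Zariski-closed families over $T$ and are permuted by translations. By flatness, $\Lambda_t$ lies over $X_t$. The next lemma is the usual principle of Lagrangian specialization \cite{FKM}.

\begin{lemma}\label{L:iso} Each $\Lambda_t$ is isotropic.\end{lemma}
\begin{proof} Pull the family back to a smooth curve which passes through $t$ and meets the dense orbit, with local parameter $s$ at $t$. By flatness every component of the total space dominates the curve. On its normalization the Liouville form $\theta$ satisfies $\theta\wedge ds=0$, since the general fiber is isotropic. Near a general point of a component of $\{s=0\}$ one has $s=u^e$ for a local coordinate $u$. So $\theta\wedge du=0$, and $\theta$ restricts to zero on $\{u=0\}$.
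\end{proof}

\subsection{Construction of $\cB$}\label{S:finite} For $t\in T$ and $\fh\subsetneq\fg$, consider the closed analytic set
$$C(t,\fh):=\{y\in\fh\mid(\exp y,\xi)\in\Lambda_t\text{ for some }\xi\in\fh^\perp\smallsetminus0\}.$$
Call $\fh$ \emph{tame} if $C(t,\fh)$ is discrete for every $t\in T$. In that case every translate of $\fh$ is transverse to the lifted strata outside a closed discrete set.

\begin{proposition}\label{P:finite}
There is a finite set $\cB\ni0$ of connected algebraic subgroups such that, if $\fh$ is not tame, some $B\in\cB$ satisfies
\begin{equation}\label{E:bad}\fh+\fb\ne\fg\qquad\text{and}\qquad\dim(\fh\cap\fb)+d_X(B)>\dim B.\end{equation}
\end{proposition}

\begin{proof} \emph{Step 1: some connected algebraic subgroup satisfies \eqref{E:bad}.} Suppose $C(t,\fh)$ is not discrete. It is then uncountable, so the analytic set
$$\{(y,\xi)\in\fh\times(\fh^\perp\smallsetminus0)\mid(\exp y,\xi)\in\Lambda_t\}$$
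has an irreducible component $M$ on which $y$ is not constant. After translating $t$, we may assume that $y$ takes the value $0$ on $M$. Let $B$ be the smallest algebraic subgroup containing $\exp y$ for all $(y,\xi)\in M$. As $M$ is connected, $B$ is connected and $y\in\fb$ on $M$.

Let $V$ and $V'$ be the Zariski closures of the images of $M$ under $(y,\exp y)$ and $(y,\exp y,\xi)$. They are irreducible, $V'\to V$ is dominant, and
$$V\subset(\fh\cap\fb)\times(X_t\cap B).$$
Consider the holomorphic map $\delta:V\to B$, $(y,b)\mapsto b-\exp y$. Choose a point $p$ in the image of $M$ such that every component of $\delta^{-1}(0)$ through $p$ contains this whole image. Fact \ref{F:Ax} gives
$$1\le\dim_p\delta^{-1}(0)\le\dim V-\dim B.$$
This proves the inequality in \eqref{E:bad}.

By semicontinuity of fiber dimension, it also shows that $\delta$ has generic rank $\dim B$. So does the composite $V'\to V\to B$. Its differential is the $\fb$-valued form $\omega-dy$, where $\omega$ is the Maurer--Cartan form of $B$. On $V'$ one has $\langle\xi,dy\rangle=0$ because $\xi\in\fh^\perp$, and $\langle\xi,\omega\rangle=0$ by Lemma \ref{L:iso}. Hence at a general point of $V'$ the non-zero covector $\xi$ kills $\fb$ as well as $\fh$. Thus $\fh+\fb\ne\fg$.

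\emph{Step 2: finitely many subgroups suffice.} This is a variant of the compactness argument behind the uniform Ax theorem \cite{Ki}. Let ${\rm Gr}$ be the variety of proper subspaces of $\fg$. The $C(t,\fh)$ are the fibers of a closed analytic subset of the tautological bundle on $T\times{\rm Gr}$. By the Cartan--Remmert semicontinuity theorem,
$$\Sigma:=\{(t,\fh)\mid\dim_0C(t,\fh)\ge1\}$$
is a closed analytic subset of the projective variety $T\times{\rm Gr}$. It therefore has finitely many irreducible components. Translating $t$, one sees that its image in ${\rm Gr}$ is the set of subspaces which are not tame.

For each $B$, condition \eqref{E:bad} defines a closed subvariety $\sigma_B\subset{\rm Gr}$. There are countably many $B$, and the $T\times\sigma_B$ cover $\Sigma$ by Step 1. By Baire's theorem each component of $\Sigma$ lies in one of them.
\end{proof}

\noindent From now on $\cB$ is this set.

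\begin{lemma}\label{L:slice} Every $\fh\subsetneq\fg$ contains a tame subspace $\fh_1$ of codimension $\kappa(\fh)$ in $\fg$.\end{lemma}
\begin{proof} Choose $\fh_1\subset\fh$ of that codimension in general position, so that for each $B\in\cB$ the map $\fh_1\to(\fh+\fb)/\fb$ is injective or surjective. Suppose $(\fh_1,B)$ satisfies \eqref{E:bad}. As $d_X(B)\le\dim B$, we have $\fh_1\cap\fb\ne0$. So $\fh+\fb=\fh_1+\fb\ne\fg$, and
$$\dim(\fh_1\cap\fb)=\dim B+\codim(\fh+\fb)-\kappa(\fh)\le\dim B-d_X(B).$$
This contradicts \eqref{E:bad}.
\end{proof}

\subsection{Construction of an exhaustion function}\label{S:cutoff} Let $\fh$ be tame of codimension $k$. Choose a Hermitian norm on $\fg$ and an orthogonal decomposition $\fg=\fh\times\C^k$, with projection $q:\fg\to\C^k$. Write points as $(y,z)$ and covectors as $(\eta,\zeta)$. For $c\in\C^k$ and $\epsilon>0$, let $N(c,\epsilon)\subset\fh$ be the set of those $y$ for which there exist $z$ and $0\neq(\eta,\zeta)\in\wt\Lambda_{(y,z)}$ with
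$$|z-c|\le\epsilon,\qquad|\eta|\le\epsilon|\zeta|.$$

\begin{proposition}\label{P:cutoff}
There is $\epsilon>0$ such that, for every $c\in\C^k$, there is a smooth proper function $\phi:\fh\to[0,\infty)$ with $|d\phi|\le1$ which is constant near each point of $N(c,\epsilon)$.
\end{proposition}

\begin{proof} Let $N^+(c,\epsilon)$ be the closed $\epsilon$-neighborhood of $N(c,\epsilon)$. We claim that for some $\epsilon$ the following holds.
\begin{itemize}
\item[$(*)$] For all $c$ and $y$, the set $N^+(c,\epsilon)\cap\overline B(y,1)$ is covered by finitely many open balls whose diameters add up to at most $1/2$.
\end{itemize}
Otherwise $(*)$ fails for a sequence $(\epsilon_j,c_j,y_j)$ with $\epsilon_j\to0$. Let $t_j\in T$ be the translate of $(X,\Lambda)$ by $-\exp(y_j,c_j)$. As $T$ is compact, we may assume $t_j\to t$. Cover the finite set $C(t,\fh)\cap\overline B(0,1)$ by open balls as in $(*)$. For each $j$ there is a point
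$$y'_j\in(N^+(c_j,\epsilon_j)-y_j)\cap\overline B(0,1)$$
outside these balls. Normalize the corresponding covectors to have length one and pass to a convergent subsequence. The limit covector has $\eta=0$. Since the family $(\Lambda_t)$ is closed, $\lim y_j'\in C(t,\fh)$. This is a contradiction, so the claim holds.

Now fix $c$. Let $\phi_0(y)$ be the infimum, over polygonal paths from $0$ to $y$, of the length of the part of the path outside $N^+(c,\epsilon)$. The function $\phi_0$ is $1$-Lipschitz, and it is constant on $B(y,\epsilon)$ for $y\in N(c,\epsilon)$. A path from $0$ to $y$ contains $\lfloor|y|\rfloor$ successive arcs, each running inside a unit ball from its center to its boundary. Projecting by the distance to the center and using $(*)$, we see that each arc has length at least $1/2$ outside $N^+(c,\epsilon)$. So $\phi_0(y)\ge(|y|-1)/2$. Take for $\phi$ the convolution of $\phi_0$ with a smooth probability density supported in $B(0,\epsilon/2)$.
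\end{proof}

\section{Proofs}\label{S:proofs}

\subsection{Proof of Theorem \ref{T:sheaf}} We first assume that $\fh$ is tame, and keep the notation of \S\ref{S:cutoff}. For $D\subset\C^k$ write $\fg_D:=\fh\times D$. Let $E\subset\C^k$ be a complex affine subspace. Call a complex on $\fg_E$ \emph{admissible} if it is locally the restriction of an object of $\pD^{\ge0}_\cS(V)$, with $V\subset\fg$ open.

\begin{proposition}\label{P:tame}
If $K$ is admissible and $c\in E$, then $H^i(\fg_E,\fg_c;K)=0$ for $i\le-k$.
\end{proposition}

\noindent The proof occupies \S\S\ref{S:local}--\ref{S:glue}. We may assume $\dim E>0$.

\subsubsection{A local estimate}\label{S:local}

\begin{lemma}\label{L:local}
Let $x=(y,z)\in\fg_E$. Let $\rho$ be a smooth real function near $z$ in $E$ with $d\rho(z)\ne0$, and set $Z:=\{\rho\ge\rho(z)\}$. Then $(R\Gamma_{q^{-1}Z}K)_x\in D^{>-k}$.
\end{lemma}

\begin{proof} Near $x$, write $K$ as the restriction of $K_0\in\pD^{\ge0}_\cS(V)$. Set $r(y')=|y'-y|^2$. There is a small open ball $\Omega\subset\fh$ centered at $y$ such that
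\begin{equation}\label{E:Milnor}
(u\,dr,\zeta)\notin\wt\Lambda_{(y',z)}\qquad\text{for }y'\in\overline\Omega\smallsetminus\{y\},\ u\in\R,\ (u,\zeta)\ne0.
\end{equation}
For $u=0$ this is tameness. If it failed with $u\ne0$ arbitrarily near $y$, the curve selection lemma would give an analytic arc of such covectors along which $r\to0$. The Liouville form restricts to $u\,dr$ on this arc and vanishes on it. So $r$ would be constant on the arc, which is absurd.

By compactness, \eqref{E:Milnor} remains true on $\partial\Omega\times\Delta$ for a small ball $\Delta\subset\C^k$ around $z$. On $\fg_\Delta$ consider $K_1:=(K_0)_{\Omega\times\Delta}$, and put $P:=Rq_*K_1$. By Fact \ref{F:KS} (2), $\MS(K_1)$ contains no non-zero covector with $\eta=0$ over $\partial\Omega\times\Delta$, nor over $(\overline\Omega\smallsetminus\{y\})\times\{z\}$. By Fact \ref{F:KS} (3), the same holds for $K_1|_{\fg_E}$. Hence the restriction of $R\Gamma_{q^{-1}Z}(K_1|_{\fg_E})$ to $q^{-1}(z)$ is supported at $x$, and proper base change gives
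\begin{equation}\label{E:stalk}(R\Gamma_{q^{-1}Z}K)_x\simeq(R\Gamma_Z(P|_E))_z.\end{equation}

By Fact \ref{F:KS} (4), $\MS(P)$ lies in the union of the zero section and the image of the part of $\wt\Lambda\cap\{\eta=0\}$ over $\Omega\times\Delta$. After projectivization this is a proper image, since nothing lies over $\partial\Omega\times\Delta$. The union is therefore closed, analytic, conic and isotropic. As $\Omega\times\Delta$ is Stein, Fact \ref{F:KS} (5) and (6) give $P\in\pD^{\ge0}$.

It follows that $P\in D^{\ge-k}$. Moreover $\mathcal H^{-k}P$ is locally constant outside a nowhere dense analytic set, and has no non-zero local section supported in that set. So a section of $\mathcal H^{-k}P$ over a ball which vanishes at one point vanishes identically. A germ at $z$ of $\mathcal H^{-k}P|_E$ extends to a ball of $\C^k$. If it is supported in $Z$, it vanishes at points of $E$ arbitrarily near $z$, hence is zero. Thus the right side of \eqref{E:stalk} lies in $D^{>-k}$.
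\end{proof}

\subsubsection{Thin tubes}\label{S:tube} Call a non-empty convex open set $D\subset E$ \emph{good} if $H^i(\fg_D,\fg_c;K)=0$ for all $c\in D$ and $i\le-k$. We show that $D$ is good if its diameter is at most the $\epsilon$ of Proposition \ref{P:cutoff}.

Fix $c\in D$ and let $\phi$ be the corresponding function. Let $\rho:E\to[0,\infty)$ be positively homogeneous of degree one in $z-c$, smooth and positive away from $c$, with $\{\rho\le1\}\subset D$. Euler's identity gives $|d\rho|\ge1/\epsilon$. For $0<\lambda\le1$, consider the proper function
$$\Psi(y,z):=\rho(z)+\lambda\phi(y).$$
For $u\ge0$, the covector $d\Psi+u\,d\rho=(\lambda\,d\phi,(1+u)d\rho)$ is non-zero and satisfies $|\eta|\le\epsilon|\zeta|$. Let $\tau>0$ and $F:=R\Gamma_{\{\rho\ge\tau\}}K$. We claim that
\begin{equation}\label{E:Morse}(R\Gamma_{\{\Psi\ge\Psi(x)\}}F)_x\in D^{>-k}\qquad\text{whenever }\Psi(x)<1.\end{equation}
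Write $x=(y,z)$; we may assume $\rho(z)\ge\tau$.
\begin{itemize}
\item If $y\in N(c,\epsilon)$ then $\phi$ is constant near $y$. Near $x$ one has $\{\rho\ge\tau,\ \Psi\ge\Psi(x)\}=\{\rho\ge\rho(z)\}$, and Lemma \ref{L:local} applies.
\item If $y\notin N(c,\epsilon)$, every non-zero covector of $\wt\Lambda_x$ has $|\eta|>\epsilon|\zeta|$. By Fact \ref{F:KS} (3), so does every non-zero covector of $\MS(K)$ at $x$. By Fact \ref{F:KS} (2), $d\Psi(x)\notin\MS(F)$, and the stalk is zero.
\end{itemize}

Set $V^i_s:=H^i(\{\Psi<s\},F)$. As $\Psi$ is proper, \eqref{E:Morse} shows that
$$\varinjlim_{s'>s}V^i_{s'}\to V^i_s\quad\text{is injective for }s<1,\ i\le-k.$$
We deduce that $V^i_s=0$ for $s\le1$ and $i\le-k$, by increasing induction on $i$. Indeed, once all $V^{i-1}_s$ vanish, the Milnor sequence gives $V^i_s=\varprojlim_{s'<s}V^i_{s'}$. So for $v\in V^i_s$, the set of $s'\in[0,s]$ at which $v$ restricts to zero contains $0$ and is open and closed.

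We have shown that $H^i(\{\Psi<s\},\{\Psi<s,\rho<\tau\};K)=0$ for $i\le-k$. For $s<1$, consider the compact set $Q=\{\Psi\le s\}$. Taking the direct limit over $s'\downarrow s$ and $\tau\downarrow0$ gives
$$H^i(Q,Q\cap\fg_c;K)=0\qquad\text{for }i\le-k.$$
As $\rho,\lambda,s$ vary, the sets $Q$ are cofinal among the compact subsets of $\fg_D$. The Milnor sequence of an exhaustion by such sets shows that $D$ is good.

\subsubsection{Gluing}\label{S:glue} Suppose $D=D_1\cup D_2$ is convex and that $D_1$, $D_2$ and $D_{12}=D_1\cap D_2$ are good. For $c\in D_{12}$, the exact sequence of the triple $(\fg_{D_2},\fg_{D_{12}},\fg_c)$ and excision give
$$H^i(\fg_D,\fg_{D_1};K)=H^i(\fg_{D_2},\fg_{D_{12}};K)=0\qquad\text{for }i\le-k.$$
Hence $H^i(\fg_D,\fg_c;K)=0$ in these degrees for every $c\in D_1$, and by symmetry for every $c\in D_2$. So $D$ is good. By repeatedly cutting a box into two overlapping boxes, we find that all bounded open boxes in $E$ are good. By the Milnor sequence, so is $E$. This proves Proposition \ref{P:tame}.

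\subsubsection{The general case}\label{S:general} Let $\fh$ and $L$ be arbitrary. Choose $\fh_1\subset\fh$ as in Lemma \ref{L:slice} and a translate $L_1\subset L$ of $\fh_1$. Apply Proposition \ref{P:tame} to $\fh_1$, with $E=\fg/\fh_1$ and with $E=L/\fh_1$. For $i\le-\kappa(\fh)$, the outer terms of
$$H^{i-1}(L,L_1;K)\to H^i(\fg,L;K)\to H^i(\fg,L_1;K)$$
vanish. This proves Theorem \ref{T:sheaf}. \qed

\subsection{Proof of Theorem \ref{T:homotopy}}

\subsubsection{The tame case} Assume $\fh$ is tame of codimension $k\le n$, and write $Y_D:=\wt f^{-1}(\fg_D)$. Now call $D\subset\C^k$ good if $(Y_D,Y_c)$ is $(n-k)$-connected for all $c\in D$. The argument of \S\ref{S:glue} still applies, because $(n-k)$-connected maps are stable under homotopy pushouts and increasing unions. So it suffices to treat $D$ of diameter at most $\epsilon$.

Let $\gamma:(D^i,S^{i-1})\to(Y_D,Y_c)$ with $i\le n-k$. Take $\rho$, $\lambda$, $\Psi$ as in \S\ref{S:tube} with $E=\C^k$, and pull them back to $\wt Y$. We choose them so that $\gamma$ lands in $\{\Psi\le s\}$ for some $s<1$. The function $\Psi$ is proper since $f$ is finite. The analytic set $Y_c$ is a strong deformation retract of a neighborhood in $Y_D$. Choose a regular value $\tau>0$ of $\rho$ so small that the compact set
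$$R:=\{\rho\le\tau,\ \Psi\le1\}$$
lies in this neighborhood. It is enough to deform $\gamma$ into $R$ relative to $S^{i-1}$.

Consider the manifold with boundary $W=\{\rho\ge\tau\}\subset\wt Y$, and the open set $O$ on which $\phi$ is locally constant. By (A1) and the estimate on $d\Psi+u\,d\rho$ in \S\ref{S:tube}, the following hold on the compact set $W\cap\{\Psi\le1\}$.
\begin{itemize}
\item[(i)] The critical points of $\Psi$ lie in $O$.
\item[(ii)] On $\partial W$, one has $d\Psi\notin\R_{\le0}\,d\rho$. (On $O$ this holds because $\tau$ is a regular value.)
\end{itemize}
The Levi form of $-e^{-a\rho}$ on $\C^k\smallsetminus\{c\}$ is $ae^{-a\rho}(\partial\bar\partial\rho-a|\partial\rho|^2)$, and ${\rm Re}\,\partial\rho(z-c)=\rho/2$. Fix $a>0$ so large that this form is negative on the line $\C(z-c)$ whenever $\tau\le\rho(z)\le1$.

The manifold $\wt Y$ is Stein, being finite over $\fg$. So we can choose a holomorphic function $\ell$, as small as we like on our compact set, such that
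$$\Theta:=-e^{-a\Psi}+{\rm Re}\,\ell$$
and $\Theta|_{\partial W}$ are Morse there, and $\Theta$ still satisfies (i) and (ii).

We bound the index of a critical point of $\Theta$ as in \cite{AF}. On $O$, the Levi form of $\Theta$ is a positive multiple of the pullback of that of $-e^{-a\rho}$. It is therefore non-positive on a complex subspace $U$ of the tangent space with $\dim U\ge n-k+1$, namely the preimage of $\C(z-c)$. Thus ${\rm Hess}(v)+{\rm Hess}(\sqrt{-1}\,v)\le0$ for $v\in U$. If $U^+$ is a maximal real subspace on which the Hessian is positive definite, then $U^+\cap\sqrt{-1}\,U^+\cap U=0$. Counting dimensions, the index is at least $n-k+1$.

For $\ell$ small, there is a regular value $s'$ of $\Theta$ and $\Theta|_{\partial W}$ such that
$$W\cap\{\Psi\le s\}\subset W':=W\cap\{\Psi\le1,\ \Theta\le s'\}\subset\{\Psi<1\}.$$
By (ii), $\Theta$ increases towards the interior at each critical point of $\Theta|_{\partial W}$. Such a point adds the same cell to a sublevel set and to its intersection with $\partial W$. By Morse theory, $W'$ is thus obtained up to homotopy from $W'\cap\partial W$ by attaching cells of dimension $\ge n-k+1$. So $(W'\cup R,R)$ is $(n-k)$-connected, and $\gamma$ deforms into $R$.

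\subsubsection{The general case} Let $m=n-\kappa(\fh)\ge0$ and take $L_1\subset L$ as in \S\ref{S:general}. By the tame case, $(\wt Y,Y_{L_1})$ is $m$-connected. This settles $m=0$.

Suppose $m\ge1$. For a local system $\cL$ on $Y_L$, the complex $\wt f_*\cL[n]$ on $L$ is admissible by (A2), since $\cL$ extends to a neighborhood in $\wt Y$ of each fiber of $\wt f$. Proposition \ref{P:tame} and Lemma \ref{L:H0} show that $(Y_L,Y_{L_1})$ is $1$-connected. This settles $m=1$.

If $m\ge2$, it follows that $Y_L\to\wt Y$ is bijective on $\pi_0$ and on $\pi_1$. Theorem \ref{T:sheaf} gives $H^j(\wt Y,Y_L;\cL)=0$ for $j\le m$ and every local system $\cL$ on $\wt Y$. Take for $\cL$ the direct image of $\Q/\Z$ from the universal cover of a component. We find that the integral homology of the pair of universal covers vanishes in degrees $\le m$. The relative Hurewicz theorem concludes the proof. \qed

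\subsection{Proof of Corollary \ref{C:Bertini}} Write $\kappa=\kappa(\fh)$ and choose $\fh_1$ as in Lemma \ref{L:slice}; in case (2), $\fh_1=\fh$. Let $\fg^\circ\subset\fg$ be the open set where $\wt\Lambda$ contains no non-zero covector of $\fh_1^\perp$. For each translate $L_1$ of $\fh_1$, the set $C:=L_1\smallsetminus\fg^\circ$ is discrete. In case (2), Sard's theorem shows that $C=\emptyset$ for almost every $L=L_1$, and we only consider such $L$.

Assume first that $Y$ is smooth. Let $\cL$ be a local system on $\wt Y$ and $K=R\wt f_*\cL[n]$. Consider the restriction maps
$$H^0(\wt Y,\cL)=H^{-n}(\fg,K)\to H^{-n}(L_1,K)\to H^{-n}(L_1\smallsetminus C,K)\to H^0(Y_{L_1\smallsetminus C},\cL).$$
The first is bijective by Proposition \ref{P:tame}, as $\kappa\le n-1$. The second is the identity in case (2). In case (1) it is bijective because $K|_{L_1}\in\pD^{\ge-\kappa}$, so that $R\Gamma_C(K|_{L_1})\in D^{\ge-\kappa}$, and $-\kappa\ge-n+2$.

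Over $\fg^\circ$, the subspace $L_1$ is non-characteristic for $K$, and it is transverse to $\wt f$ by (A1). Fact \ref{F:KS} (3) and base change for $i^!$ then show that $R\wt f_*\cL$ commutes with restriction to $L_1\smallsetminus C$. So the third map is bijective too. By Lemma \ref{L:H0},
\begin{equation}\label{E:one}(\wt Y,Y_{L_1\smallsetminus C})\ \text{ is $1$-connected.}\end{equation}

Now let $Y$ be arbitrary, and let $Y'$ be an irreducible component of $\wt Y$. Let $Y''$ be the set of points of $Y'\cap\wt Y^{\rm sm}$ lying over $L\cap\fg^\circ$. It is a manifold, and $Y''\to L/\fh_1$ is a submersion. Its fibers are non-empty and connected, by \eqref{E:one} applied to $Y^{\rm sm}$. Hence $Y''$ is connected.

For $L_1\subset L$, the set $Y'\cap Y_{L_1}$ has dimension $\ge n-\kappa\ge1$ at each of its points. Its part over $C$ is discrete. Its part over $\fg^\circ$ lying in the singular locus of $\wt Y$ has dimension $<n-\kappa$, by (A1) and transversality to the strata. So $Y''$ is dense in $Y'\cap Y_L$, which is therefore irreducible. If $Y$ is smooth, this and \eqref{E:one} show that $(\wt Y,Y_L)$ is $1$-connected. \qed

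\subsection{Proof of Corollary \ref{C:covers}} Let $U\subset G$ be a dense open set over which $f$ is finite \'etale, and let $\pi_1(U)\to\Gamma$ be the surjection onto its monodromy group. Let $\Gamma'\subset\Gamma$ be the image of $\ker(\pi_1(U)\to\pi_1(G))$. By (PB), $\Gamma'$ acts transitively on the fiber. Every component of $f^{-1}(a+H)$ has dimension $\ge\dim H$, hence dominates $a+H$. So $f^{-1}(a+H)$ is irreducible as soon as $a+H$ meets $U$ and the image of $\pi_1(U\cap(a+H))$ in $\Gamma$ contains $\Gamma'$.

\subsubsection{Preliminary reductions} Suppose the corollary is false. As $G$ has countably many abelian subvarieties, there is a sequence of cosets $a_j+H_j$ violating this condition, such that each proper abelian subvariety contains only finitely many $H_j$.

The $H_j$ converge to $G$ in the Hausdorff metric. Otherwise a subsequence converges to a proper closed subgroup, which is killed by a non-trivial character $\chi:G\to S^1$. As $S^1$ has no small subgroups, $\chi$ kills infinitely many $H_j$. Their sum is then a proper abelian subvariety, which is excluded.

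In particular $a_j+H_j$ meets $U$ for large $j$. We may assume that the corresponding images in $\Gamma$ are all conjugate to one subgroup $\Gamma_0\not\supset\Gamma'$. Replace $\Gamma$ by its quotient by the largest normal subgroup contained in $\Gamma_0$. Then $\Gamma'\ne1$, and $\Gamma_0$ contains no non-trivial normal subgroup of $\Gamma$. We will exhibit such a subgroup.

Let $D$ be the union of those prime divisors in $G\smallsetminus U$ whose meridians are non-trivial in $\Gamma$. The monodromy factors through $\pi_1(G\smallsetminus D)$, and $D\ne\emptyset$ since $\Gamma'\ne1$. Let $G_1\ne0$ be the quotient of $G$ by the identity component of the stabilizer of $D$. Then $D$ is the preimage of a divisor $D_1\subset G_1$ with finite stabilizer. Write $\wt D\subset\fg$ and $\wt D_1\subset\fg_1$ for their preimages. The projection $\fg\smallsetminus\wt D\to\fg_1\smallsetminus\wt D_1$ is a homotopy equivalence. So loops in $\fg_1\smallsetminus\wt D_1$ have a monodromy in $\Gamma$.

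\subsubsection{A limit line} For large $j$, choose a line $\fl_j\subset\fh_j$ with non-zero image in $\fg_1$. We may assume that these images converge to a line $\fl\subset\fg_1$. Let $B\neq0$ be the Zariski closure of $\exp\fl$ in $G_1$. Choose $x\in\fg_1$ lying over a general point of $G_1/B$, and let $\Gamma_B\subset\Gamma$ be the image of $\pi_1((x+\fb)\smallsetminus\wt D_1)$.

The group $\Gamma_B$ is normal in $\Gamma$. Indeed, $G_1\smallsetminus D_1\to G_1/B$ is a fibration over a dense Zariski-open set, so the fundamental group of a general fiber has normal image in $\pi_1(G_1\smallsetminus D_1)$. The image of $\pi_1((x+\fb)\smallsetminus\wt D_1)$ is the intersection of this normal subgroup with $\pi_1(\fg_1\smallsetminus\wt D_1)=\pi_1(\fg\smallsetminus\wt D)$. It is therefore stable under conjugation by $\pi_1(G\smallsetminus D)$.

The group $\Gamma_B$ is non-trivial. Indeed, some component of $D_1$ is not $B$-invariant, hence dominates $G_1/B$. A general coset of $B$ meets it transversally at a smooth point of $D_1$. So $\Gamma_B$ contains the image of a meridian of $D$.

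The line $\fl$ is transverse in $\fb$ to every abelian subvariety of $B$. Apply Corollary \ref{C:Bertini} (2) to the complement of $D_1$ in the coset $\exp x+B$; if $\dim B=1$ this step is not needed. After moving $x$ within $x+\fb$, we get a finite bouquet of loops in $(x+\fl)\smallsetminus\wt D_1$ which generates $\Gamma_B$.

Finally, choose points $x_j\in\exp^{-1}(a_j+H_j)$ whose images in $\fg_1$ converge to $x$. The lines $x_j+\fl_j$ project isomorphically onto lines converging to $x+\fl$. For large $j$, our bouquet thus deforms, avoiding $\wt D_1$, to the image of a bouquet in $x_j+\fl_j$. So the monodromy group of $(a_j+H_j)\smallsetminus D$ contains $\Gamma_B$. This group equals that of its dense open subset $U\cap(a_j+H_j)$, which is conjugate to $\Gamma_0$. Hence $\Gamma_B\subset\Gamma_0$, a contradiction. \qed

\section{Geometric applications}\label{S:app}

\subsection{Leaves of several one-forms} For connectedness one can allow $f$ to have fibers of any dimension.

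\begin{corollary}\label{C:forms}
Let $Y$ be normal and irreducible, let $f:Y\to G$ be proper, and set $X=f(Y)$. There is a finite set $\cB$ such that $(\wt Y,Y_L)$ is $1$-connected whenever $\kappa(\fh)<\dim X$.
\end{corollary}

\begin{proof} Let $n=\dim X$, and let $U\subset X$ be a smooth dense open set over which $f$ is a topological fibration. Take $\cS$ adapted to the inclusion $j:U\to G$. For a local system $\cL$ on $\wt Y$, the sheaf $\mathcal M=(\wt f_*\cL)|_{\wt U}$ is a local system, so $K=R\wt j_*\mathcal M[n]$ lies in $\pD^{\ge0}_\cS(\fg)$. As $Y$ is normal, sections of $\cL$ extend uniquely across nowhere dense analytic sets. Hence $\mathcal H^{-n}K=\wt f_*\cL$. By proper base change, $H^{-n}(L,K)=H^0(Y_L,\cL)$. Now apply Theorem \ref{T:sheaf} and Lemma \ref{L:H0}.
\end{proof}

\noindent Together with Theorem \ref{T:homotopy}, this gives Corollary \ref{C:simple}. It also explains the alternative in Fact \ref{F:Simpson}. Take for $G$ the quotient of the Albanese variety by the largest abelian subvariety on which $\alpha$ vanishes. Then $\fh=\ker\alpha$ is transverse to every abelian subvariety of $G$, so $\kappa(\fh)=1$. The leaves are thus connected unless $f(Y)$ is a curve.

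\subsection{Algebraic cosets and exponential sums}

\begin{corollary}
Let $Y$ be irreducible of dimension $n$, and let $f:Y\to G$ be quasi-finite and satisfy \textup{(PB)}. Let $H$ be a connected algebraic subgroup of codimension $k$, with $1\le k\le n-2$, whose Lie algebra is transverse to $\cB$. Then $Z=f^{-1}(a+H)$ is irreducible for every $a\in G$. If $Y$ is smooth and $f$ is finite, the sequence
$$1\to\pi_1(Z)\to\pi_1(Y)\to\pi_1(G/H)\to1$$
is exact, and $\pi_i(Z)\simeq\pi_i(Y)$ for $2\le i<n-k$.
\end{corollary}

\begin{proof} Let $L$ be a component of $\exp^{-1}(a+H)$. The coverings $Y_L\to Z$ and $\wt Y\to Y$ have groups $\pi_1(H)$ and $\pi_1(G)$. Apply Corollary \ref{C:Bertini} (1) and Theorem \ref{T:homotopy}.
\end{proof}

\begin{corollary}
Let $X\subset\Gm^g$ be a closed subvariety of codimension $r$ whose preimage under every power map is irreducible, and let $r+2\le d<g$. There is a dense open subset, defined over $\Q$, of the space of tuples $(\lambda_1,\dots,\lambda_g)$ of linear forms on $\C^d$, on which the following holds. For all $c_1,\dots,c_g\in\C^\times$, the analytic set
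$$\{u\in\C^d\mid(c_1e^{\lambda_1(u)},\dots,c_ge^{\lambda_g(u)})\in X\}$$
is irreducible.
\end{corollary}

\begin{proof} Require that $(\lambda_i):\C^d\to\C^g$ be injective with image transverse to $\cB$. This condition is defined over $\Q$, because Lie algebras of subtori are. Apply Corollary \ref{C:Bertini} (1).
\end{proof}

\begin{remark} The exceptional subgroups cannot be dispensed with. Let $C$ be a curve of genus $\ge2$ in its Jacobian $J$, and let $X'$ be a smooth subvariety of an abelian variety $A'$. Take $Y=C\times X'$ and let $\fh$ be the kernel of a non-zero one-form on $J$. The integral of this form has discrete fibers on the connected curve $\wt C$, and it is not injective near a zero of the form. So some $(\wt Y,Y_L)$ is not $1$-connected, however large $n-k=\dim X'$ is. Here $B=A'$ contributes $\dim X'+1=n$ to $\kappa(\fh)$.
\end{remark}

\begin{remark} In the transverse case the range $n-k$ is optimal. Let $Y$ be a smooth ample divisor in an abelian variety and let $Z=Y\cap(a+H)$ be smooth of dimension $n-k\ge2$. By the classical Lefschetz theorem, $\wt Y$ is $(n-1)$-connected. If $(\wt Y,Y_L)$ were $(n-k+1)$-connected, the Stein manifold $Y_L$ would be $(n-k)$-connected, hence contractible. Then $Z$ would be homotopy equivalent to $H$, which has larger dimension. We do not claim that $n-\kappa(\fh)$ is optimal for every non-transverse $\fh$.
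\end{remark}

\begin{thebibliography}{FMZ}
\bibitem[AF]{AF} A. Andreotti and T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959).
\bibitem[Ax]{Ax} J. Ax, \emph{Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups}, Amer. J. Math. 94 (1972).
\bibitem[CS]{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).
\bibitem[De]{De} O. Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. reine angew. Math. 467 (1995).
\bibitem[DPS]{DPS} A. Dimca, S. Papadima and A. Suciu, \emph{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. reine angew. Math. 629 (2009).
\bibitem[Ey]{Ey} P. Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. 156 (2004).
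\bibitem[FKM]{FKM} W. Fulton, S. Kleiman and R. MacPherson, \emph{About the enumeration of contacts}, Lecture Notes in Math. 997 (1983).
\bibitem[FMZ]{FMZ} C. Fuchs, V. Mantova and U. Zannier, \emph{On fewnomials, integral points, and a toric version of Bertini's theorem}, J. Amer. Math. Soc. 31 (2018).
\bibitem[Ga1]{Ga1} F. Gallinaro, \emph{Exponential sums equations and tropical geometry}, Selecta Math. 29 (2023).
\bibitem[Ga2]{Ga2} F. Gallinaro, \emph{On some systems of equations in abelian varieties}, Int. Math. Res. Not. (2024).
\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Grundlehren 292, Springer, 1990.
\bibitem[Ka]{Ka} L. Katzarkov, \emph{Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications}, arXiv:alg-geom/9402012.
\bibitem[Ki]{Ki} J. Kirby, \emph{The theory of the exponential differential equations of semiabelian varieties}, Selecta Math. 15 (2009).
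\bibitem[Li]{Li} Y. Liu, \emph{A Lefschetz alternative for real characters on smooth quasi-projective varieties}, arXiv:2611.11195.
\bibitem[Ll]{Ll} C. Llosa Isenrich, \emph{K\"ahler groups and subdirect products of surface groups}, Geom. Topol. 24 (2020).
\bibitem[RG]{RG} D. Rodr\'iguez-Guzm\'an, \emph{Homotopy groups of generic leaves of logarithmic foliations}, Ann. Inst. Fourier 69 (2019).
\bibitem[Ro]{Ro} V. Rogov, \emph{The Bieri--Neumann--Strebel sets of quasi-projective groups}, arXiv:2408.06250.
\bibitem[Si]{Si} C. Simpson, \emph{Lefschetz theorems for the integral leaves of a holomorphic one-form}, Compos. Math. 87 (1993).
\bibitem[Ve]{Ve} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).
\bibitem[Ya]{Ya} K. Yamanoi, \emph{Holomorphic curves in algebraic varieties of maximal Albanese dimension}, Internat. J. Math. 26 (2015).
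\bibitem[Za]{Za} U. Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J. 153 (2010).
\end{thebibliography}
\end{document}
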